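# Lehmer's conjecture for elliptic curves over function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a non-torsion point of degree $D$ on a non-isotrivial elliptic curve over a one-variable function field has canonical height at least $c/D$. The constant is explicit and depends only on the characteristic. In particular, a section of a complex elliptic surface, over a base of any genus, has height $0$ or at least $1/600$. The proof combines the height–discrepancy inequality of Baker and Petsche with congruences at supersingular fibres. Characteristic zero is reached by reduction modulo $13$.

## 1. Introduction

Let $k$ be an algebraically closed field, $L$ the function field of a curve over $k$, and $E/L$ an elliptic curve with $j_E\notin k$. For a finite extension $L'/L$ and $P\in E(L')$, put
$$\hat h_L(P)=\frac1{2[L':L]}\lim_{n\to\infty}4^{-n}\deg_{L'}x([2^n]P).$$
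By the Lang–Néron theorem this vanishes only on torsion points. For $P\in E(L)$, the number $2\hat h_L(P)$ is the height of $P$ in the Mordell–Weil lattice, as in [El, Ja].

Lehmer's conjecture in this setting [Si3, Conjecture 1] asserts that $\hat h_L(P)\ge c(E/L)/D$ for every non-torsion point $P$ of degree $D$ over $L$. Division points of a fixed non-torsion point show that the exponent of $D$ cannot be improved. We prove the conjecture, with a constant independent of both $E$ and $L$.

**Theorem 1.** *Every non-torsion point $P\in E(\bar L)$ satisfies*
$$2\hat h_L(P)\ \ge\ \frac{c}{[L(P):L]},\qquad 
c=\begin{cases}1/600&\text{in characteristic }0,\\ 1/(180p)&\text{in characteristic }p\ge7,\\ 2^{-21}&\text{in characteristic }2,3,5.\end{cases}$$

No semistability or separability is assumed. Extending constants gives the same bound over global function fields.

**Corollary 2.** *In characteristic $0$, every section of every elliptic surface has Mordell–Weil height either $0$ or at least $1/600$.*

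For nonconstant $j$ this is Theorem 1 for points of $E(L)$. If $j$ is constant, the curve becomes constant over an extension of degree at most $6$. Over that extension $\hat h$ is the degree of a map of curves, so a nonzero value of $2\hat h_L$ is at least $1/3$.

Jain [Ja] found a section of height $2987/120120$. So $1/600$ is within a factor $15$ of the optimal constant.

### Previous results

The best established bound has order $D^{-2}$ and comes from the method of Hindry and Silverman [HS2]. Silverman [Si3] proved the explicit form
$$2\hat h_L(P)\ge\frac1{10500\,(\deg j_E)^2\,D^2}\qquad(\operatorname{char}k\ne2,3).$$
A preprint of Pacheco [Pa] from 2000 announces Lehmer- and Lang-type bounds for semistable curves. I have not verified it and do not use it; the later paper [Si3] treats the conjecture as open.

Lower bounds of Lang type are due to Hindry and Silverman [HS1] and, for abelian varieties, to Looper and Yap [LY] and Gao and Gu [GG]. Their constants depend on the base curve. Elkies [El] determined the minimal heights for small discriminant degree.

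Over number fields, the known exponents include $3+o(1)$ in general (Masser [Ma]) and $1+o(1)$ for curves with complex multiplication (Laurent [La]) or with a supersingular prime (Mello [Me]). This paper does not address number fields. I also do not know whether the dependence on $p$ in Theorem 1 is necessary.

### Method

Following Hindry and Silverman, Baker and Petsche [BP] expand $\sum\hat h(P-Q)$ in local heights. They obtain a nonnegative congruence term and a discrepancy on the skeleta of the bad fibres, which is nonnegative by Parseval's formula. We use this identity as a bilinear form on cycles.

In characteristic $p$, a Frobenius twist of a Galois orbit $Z$ is congruent to $[p]_*Z$ at every supersingular fibre. If the height is small, the discrepancy pairing of $Z$ with $[p]_*Z$ is then too negative for a positive semidefinite form. The Frobenius congruence is Dobrowolski's idea [Do]. Supersingular primes were used for height bounds over number fields by Habegger [Ha] and, in Dobrowolski's manner, by Mello [Me].

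In characteristic $0$, it follows that an orbit of small height becomes torsion modulo $13$. After adding a suitable set of torsion points, we obtain a cycle of small discrepancy whose reduction has large discrepancy. An inequality on the circle (Lemma 10) shows that such a jump costs a definite amount of height.

## 2. Reduction to one curve

From now on $K=k(t)$, $\hat h=\hat h_K$, and $E/K$ is the following curve. We call the poles of $j_E$ *cusps*.

- If $\operatorname{char}k\ne2$, then $E$ is $y^2=x(x-1)(x-t)$. The cusps are $0,1,\infty$, each a double pole.
- If $\operatorname{char}k=2$, then $E$ is $y^2+txy+y=x^3$. Here $\Delta=t^3+1$ and $j_E=t^{12}/(t^3+1)$. There are four cusps, all rational over $\mathbb F_4$.

The equation has good reduction at every other place of $K/k$. Put
$$\ell_v=\max(0,-v(j_E)),\qquad \chi=\frac1{12}\sum_v\ell_v .$$
Thus $\chi=1/2$ in the first case and $\chi=1$ in the second. In both cases there are $2+2\chi$ cusps.

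For a non-torsion point $P\in E(\bar K)$ put
$$d(P)=[K(x(P)):K],\qquad \eta(P)=2d(P)\hat h(P)/\chi .$$

**Theorem 3.** *We have $\eta(P)\ge1/50$ in characteristics $0$ and $13$, $\eta(P)\ge 1/(15p)$ in characteristic $p\ge7$, and $\eta(P)\ge2^{-17}$ in characteristics $2,3,5$.*

*Theorem 3 implies Theorem 1.* Let $E'/L$ be non-isotrivial and let $P'$ be a non-torsion point on it. Since $\hat h_{L(P')}=[L(P'):L]\,\hat h_L$, we may assume that $P'\in E'(L)$.

Choose $t\in\bar L$ with $j_E(t)=j_{E'}$, and put $L'=L(t)$. Then $L'\supset K$ and $[L':L]\le12\chi$. There is an isomorphism $E'\to E$ over a separable extension of $L'$, unique up to sign. The image $P$ of $P'$ therefore has $x(P)\in L'$. Hence
$$12\chi\cdot2\hat h_L(P')\ge2\hat h_{L'}(P')=2[L':K]\,\hat h(P)\ge\chi\,\eta(P).$$
So $2\hat h_L(P')\ge\eta(P)/12$. ∎

## 3. Heights and discrepancy

### Local heights

For each place $v$, fix an embedding $\bar K\subset\bar K_v$ and extend the normalized valuation $v$. We use the standard theory of Tate curves and local heights [Si2, Chapters V and VI], [Ta]; see also [Si3] for function fields.

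At a good place, put $x_v=x$ and $r_v=0$. At a cusp, $E$ is a quadratic twist of a Tate curve $\bar K_v^*/q^{\mathbb Z}$ with $v(q)=\ell_v$. There we let $r_v:E(\bar K_v)\to\mathbb R/\mathbb Z$ be the homomorphism $u\mapsto v(u)/\ell_v$, and we let $x_v$ be Tate's coordinate
$$x_v=\sum_{n\in\mathbb Z}\frac{q^nu}{(1-q^nu)^2}-2\sum_{n\ge1}\frac{q^n}{(1-q^n)^2}.$$

In all cases $x_v=\alpha_vx+\beta_v$ with $\alpha_v,\beta_v\in K_v$. Comparing discriminants gives $6v(\alpha_v)=\ell_v-v(\Delta)$, so
$$\sum_vv(\alpha_v)=2\chi.\tag{1}$$
Write $\|r\|$ for the distance from $r$ to $\mathbb Z$. The series for $x_v$ shows that, for $P\neq O$,
$$\ell_v\|r_v(P)\|=\min\bigl\{\max\{v(x_v(P)),0\},\ \ell_v/2\bigr\}.\tag{2}$$

Put
$$\iota_v(P)=\tfrac12\max\{0,-v(x_v(P))\},$$
$$g_v(r)=\frac{\ell_v}2\Bigl(\|r\|^2-\|r\|+\frac16\Bigr)=\ell_v\sum_{n\ne0}\frac{e^{2\pi inr}}{4\pi^2n^2}.$$
The Néron function is $\lambda_v=\iota_v+g_v\circ r_v$. Let $\Gamma=\operatorname{Aut}(\bar K/K)$. For every finite $\Gamma$-stable set $A\subset E(\bar K)\setminus\{O\}$,
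$$\sum_{P\in A}\hat h(P)=\sum_v\sum_{P\in A}\lambda_v(P).\tag{3}$$

### Cycles

A *cycle* is a finite sum $A=\sum A(P)(P)$ of points of $E(\bar K)$, with integer coefficients, that is invariant under $\Gamma$ and under $[-1]$. Sums over $P\in A$ are counted with multiplicity. Put
$$|A|=\sum_{P\in A}1,\qquad H(A)=\sum_{P\in A}\hat h(P),\qquad \nu_{v,A}=\sum_{P\in A}\delta_{r_v(P)},\qquad U_{v,A}=g_v*\nu_{v,A}.$$
The function $U_{v,A}$ has mean zero. At a cusp, $U_{v,A}$ and $|A|$ determine $\nu_{v,A}$. The Fourier coefficients of $\nu_{v,A}$ are real, because $A$ is symmetric. Define
$$\langle A,B\rangle=\sum_v\int U_{v,A}\,d\nu_{v,B}=\sum_v\sum_{n\ne0}\frac{\ell_v\,\hat\nu_{v,A}(n)\,\hat\nu_{v,B}(n)}{4\pi^2n^2},\tag{4}$$
and put $\mathcal D(A)=\langle A,A\rangle$. Thus $\mathcal D(A)/|A|^2$ is the sum of the retraction discrepancies of [BP].

Put $I_v(A,B)=\sum_{P\ne Q}A(P)B(Q)\,\iota_v(P-Q)$. Evaluate $\sum_{P\in A,\,Q\in B}\hat h(P-Q)$ once by the parallelogram law and once by (3). Since $\sum_vg_v(0)=\chi$, we obtain the height–discrepancy identity
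$$|B|H(A)+|A|H(B)=\langle A,B\rangle-\chi\sum_PA(P)B(P)+\sum_vI_v(A,B).\tag{5}$$

We record two special cases. If all coefficients of $A$ are $0$ or $1$, then
$$\mathcal D(A)\le|A|\,\bigl(\chi+2H(A)\bigr).\tag{6}$$
If $\operatorname{char}k=0$ and $A$ is supported on torsion points, then
$$\mathcal D(A)=\chi\sum_PA(P)^2.\tag{7}$$
Indeed, formal groups are torsion-free in residue characteristic $0$, so every $I_v(A,A)$ vanishes.

### Polynomials

A *form of degree $d$* is a nonzero polynomial $F\in K[x]$ together with an integer $d\ge\deg F$. It defines the effective cycle
$$Z_F=\operatorname{div}(F)+2d\,(O)$$
of degree $N=2d$.

Suppose that the equation of $E$ has good reduction at some valuation, and that $F$ is primitive there. Then $Z_F$ reduces to the cycle of the reduced form, as one sees by factoring $F$ into primitive linear forms.

Writing $F=\sum a_ix_v^i$, define a function on $\mathbb R/\mathbb Z$ by
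$$\Phi_{v,F}(r)=\min_i\bigl(v(a_i)+i\ell_v\|r\|\bigr)+Ng_v(r).$$

**Lemma 4.**

(a) *For $P\ne O$ we have $v(F(P))+N\lambda_v(P)\ge\Phi_{v,F}(r_v(P))$. This also holds for forms over $K_v$.*

(b) *We have $\Phi_{v,F}=U_{v,Z_F}+c_v(F)$, where the $c_v(F)$ are constants with $\sum_vc_v(F)=-H(Z_F)$.*

*Proof.* (a) If $v(x_v(P))\ge0$, then $v(x_v(P))\ge\ell_v\|r_v(P)\|$ by (2). Otherwise $r_v(P)=0$, and $v(x_v(P)^i)\ge-N\iota_v(P)$ for $i\le d$. In both cases apply the ultrametric inequality.

(b) Let $e=\deg F$ and $F=a\prod_{i=1}^e(x-x(Q_i))$. Put $r_i=r_v(Q_i)$. Multiplicativity of Gauss norms and (2) give
$$\min_i\bigl(v(a_i)+i\ell_v\|r\|\bigr)=v(a\alpha_v^{-e})+\sum_{i=1}^e\bigl(\ell_v\min(\|r\|,\|r_i\|)-2\iota_v(Q_i)\bigr).$$
A direct computation gives
$$g_v(r-r_i)+g_v(r+r_i)=2g_v(r)+2g_v(r_i)+\ell_v\min(\|r\|,\|r_i\|)-\ell_v/6.$$
The point $O$ contributes $(N-2e)g_v(r)$ to $U_{v,Z_F}$. Therefore
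$$\Phi_{v,F}-U_{v,Z_F}=v(a)-e\,v(\alpha_v)+\frac{e\ell_v}6-2\sum_{i=1}^e\lambda_v(Q_i).$$
This is constant. Sum over $v$, using the product formula, (1) and (3). ∎

For a non-torsion point $P$, let $Z(P)=Z_F$, where $F$ is the minimal polynomial of $x(P)$, taken as a form of degree $d(P)$. Then $H(Z(P))=\chi\,\eta(P)$.

If $F$ is inseparable, then $Z(P)$ has multiplicities and (6) does not apply. The next bound holds in all cases.

**Lemma 5.** *With $Z=Z(P)$, $N=|Z|$ and $H=H(Z)$, we have $\mathcal D(Z)\le2N(\chi+H)$.*

*Proof.* If $F$ is separable, use (6). Otherwise $\operatorname{char}k=p>0$ and $F\in K[x^p]$. Let $G=\partial F/\partial t$. Then $G\neq0$, since otherwise $F$ would be a $p$-th power. As $F$ is monic, $\deg G<\deg F$. So $G$ vanishes at no point of $Z$.

Let $\pi$ be a uniformizer at $v$. Extend $\partial=d/d\pi$ to $K_v[x]$ by $\partial x=0$, so that $\partial F=(dt/d\pi)\,G$. We claim that, for $Q\in Z$,
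$$v\bigl((\partial F)(Q)\bigr)+N\lambda_v(Q)\ge\Phi_{v,F}(r_v(Q))-\begin{cases}1&\text{if $v$ is a cusp,}\\0&\text{otherwise.}\end{cases}$$

At a cusp, write $F=\sum_{p\mid i}a_ix_v^i$. Since $\partial$ kills $p$-th powers, $\partial F=\sum(\partial a_i)x_v^i$. Now $v(\partial a_i)\ge v(a_i)-1$, and Lemma 4(a) gives the claim.

At a good place, write $F=\pi^cF_0$ with $F_0$ primitive, so that $\Phi_{v,F}=c$. Since $F_0(Q)=0$, we have $(\partial F)(Q)=\pi^c(\partial F_0)(Q)$. The polynomial $\partial F_0$ is integral, and Lemma 4(a) again gives the claim.

Sum the claim over $v$ and over $Q\in Z$. The terms $v(G(Q))$ sum to zero by the product formula, and $\sum_vv(dt/d\pi)=-2$. By (3) and Lemma 4(b),
$$-2N+NH\ \ge\ \mathcal D(Z)-NH-(2+2\chi)N.$$
This is the assertion. ∎

## 4. Positive characteristic

In this section $\operatorname{char}k=p>0$.

**Lemma 6.** *There are $(p-1)\chi$ good places $t=a$, with $a\in\mathbb F_{p^2}$, at which the $p^2$-power Frobenius of the fibre $E_a$ equals $\pm[p]$.*

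*Proof.* For $p=2$ take $a=0$. The curve $y^2+y=x^3$ has trace zero over $\mathbb F_2$, so the square of its Frobenius is $[-2]$.

For odd $p$, the Hasse invariant of $E$ is, up to sign, $\sum_i\binom{(p-1)/2}{i}^2t^i$. It has $(p-1)/2$ simple roots, none equal to $0$ or $1$ [Si1, V.4.1 and its proof].

At such a root $a$, the map $[p]$ is purely inseparable. It is therefore the $p^2$-power Frobenius followed by an isomorphism $E_{a^{p^2}}\to E_a$. Since $[p]$ fixes the $2$-torsion, this isomorphism acts on $x$ by an affine map taking $0,1,a^{p^2}$ to $0,1,a$. That map is the identity. So $a^{p^2}=a$ and the isomorphism is $\pm1$. ∎

Let $P$ be non-torsion. Write $Z=Z(P)=Z_F$, $N=|Z|$, $H=H(Z)$ and $Z_i=[p^i]_*Z$. Thus $|Z_i|=N$ and $H(Z_i)=p^{2i}H$.

**Lemma 7.** *For $i\ge0$ and $j\ge1$,*
$$\langle Z_i,Z_{i+j}\rangle\le-p^i(p-1)\chi N+p^{2i}(1+p^{2j})NH.$$

*Proof.* Let $\sigma$ be the automorphism of $K$ that fixes $t$ and raises elements of $k$ to the power $p^{2j}$. Put $Y=Z_{F^\sigma}$. Since $\sigma$ fixes the equation of $E$ and preserves degrees, every point of $Y$ has height $\hat h(P)$.

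The automorphism $\sigma$ fixes each cusp $v$ and extends continuously to $K_v$. It fixes $\alpha_v$ and $\beta_v$, which lie in the completion of $\mathbb F_{p^2}(t)$. Hence $\Phi_{v,F^\sigma}=\Phi_{v,F}$, and Lemma 4(b) gives $\nu_{v,Y}=\nu_{v,Z}$. As $r_v$ is a homomorphism,
$$\langle[p^i]_*Y,Z_{i+j}\rangle=\langle Z_i,Z_{i+j}\rangle.\tag{8}$$

The cycles $[p^i]_*Y$ and $Z_{i+j}$ have disjoint supports, because their points have different heights. Also $Z_j=Z_G$, where $G$ is the characteristic polynomial of $x([p^j]P)$ for the extension $K(x(P))/K$.

Let $v$ be one of the places in Lemma 6, and scale $F$ and $G$ to be primitive at $v$. The reduction of $Y$ is the image of the reduction of $Z$ under the $p^{2j}$-power Frobenius. The reduction of $Z_j$ is its image under $[p^j]$. These images agree, by Lemma 6 and the symmetry of $Z$. After scaling $G$ by a constant, we therefore have $G\equiv F^\sigma$ modulo $v$.

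For $R\in Y$, Lemma 4(a) applied to $G-F^\sigma$ gives
$$v(G(R))+N\iota_v(R)\ge1.$$
The left side equals $\sum_{Q\in Z_j}\iota_v(R-Q)$. This follows from Gauss's lemma and the quasi-parallelogram law at a good place,
$$\iota_v(R+Q)+\iota_v(R-Q)=2\iota_v(R)+2\iota_v(Q)+v(x(R)-x(Q)).$$
Thus $I_v(Y,Z_j)\ge N$.

On the formal group, $\iota_v$ is the valuation of the parameter $z=-x/y$, and $[p](z)$ is an integral power series in $z^p$. Hence $\iota_v([p]R)\ge p\,\iota_v(R)$ whenever $[p]R\neq O$. It follows that
$$I_v([p^i]_*Y,Z_{i+j})\ge p^iN.$$
Insert this in (5) at the $(p-1)\chi$ places of Lemma 6. Use $I_v\ge0$ at all other places, and apply (8). ∎

Next we control the drop in degree under $[p]$. Put $m(P)=d(P)/d([p]P)$.

**Lemma 8.** *For every non-torsion $P$ there is a non-torsion $P'$ with $\eta(P')\le\eta(P)$ and $m(P')\le p$.*

*Proof.* Suppose that $m=m(P)>p$. By induction on $d(P)$, it suffices to find a non-torsion $P'$ with $\eta(P')\le\eta(P)$ and $d(P')<d(P)$.

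The curve $E$ is ordinary; let $T$ generate $E(\bar K)[p]$. Put $M=K(x([p]P))$. The map induced by $[p]$ on the $x$-line has degree $p^2$. Its fibre over $x([p]P)$ consists of the $p$ distinct points $x(P+aT)$, $a\in\mathbb F_p$, each with multiplicity $p$.

An element of $\operatorname{Aut}(\bar K/M)$ sends $[p]P$ to $\pm[p]P$. It therefore acts on the labels $a$ by an affine map of $\mathbb F_p$. Consider the resulting group of affine maps.

If its order is divisible by $p$, it is transitive. Then $x(P)$ has separable degree $p$ over $M$, so $m=p^2$. Take $P'=[p]P$, for which $\eta(P')=\eta(P)$.

Otherwise the group has a fixed point $a$, namely the average of an orbit. Take $P'=P+aT$. Then $[K(x(P')):M]\le p<m$ and $\hat h(P')=\hat h(P)$. ∎

**Proposition 9.** *Theorem 3 holds in positive characteristic.*

*Proof.* By Lemma 8 we may assume that $m=m(P)\le p$. Write $\eta=\eta(P)=H/\chi$. We have $Z_1=m\,Z([p]P)$, so Lemma 5 gives
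$$\mathcal D(Z)\le2\chi N(1+\eta),\qquad\mathcal D(Z_1)\le2\chi N(m+p^2\eta).$$

Consider the real Hilbert space of square-summable functions of $(v,n)$, where $v$ is a cusp and $n$ is a nonzero integer. Define
$$\mathbf a(v,n)=\sqrt{\frac{\ell_v}{\chi N}}\;\frac{\hat\nu_{v,Z}(n)}{2\pi n},\qquad (S^*\mathbf f)(v,n)=\mathbf f(v,pn),\qquad\mathbf b=S^*\mathbf a.$$
The adjoint $S$ of $S^*$ is an isometry. Replacing $Z$ by $Z_i$ replaces $\mathbf a$ by $p^iS^{*i}\mathbf a$. By (4), the bounds above give
$$\|\mathbf a\|^2\le2+2\eta,\qquad\|\mathbf b\|^2\le\frac2p+2\eta.\tag{9}$$
For $j\ge1$, Lemma 7 with $i=0$ and $i=1$ gives
$$\begin{aligned}(\mathbf a,S^j\mathbf a)&\le-(p-1)p^{-j}+(p^j+p^{-j})\eta,\\ (\mathbf b,S^j\mathbf b)&\le-(p-1)p^{-j-1}+(p^j+p^{-j})\eta.\end{aligned}\tag{10}$$

*The case $p\ge7$.* We have $(\mathbf a,S\mathbf a)=(\mathbf a,\mathbf b)$. By Cauchy–Schwarz,
$$p-1-(p^2+1)\eta\le p\,\|\mathbf a\|\,\|\mathbf b\|\le2\sqrt{p(1+\eta)(1+p\eta)}\le\sqrt p\,\bigl(2+(p+1)\eta\bigr).$$
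Hence
$$p\,\eta\ \ge\ \frac{1-p^{-1}-2p^{-1/2}}{1+p^{-1/2}+p^{-3/2}+p^{-2}}.$$
For $p\ge 7$ the right side increases with $p$, and at $p=7$ it exceeds $0.069>1/15$. At $p=13$ the inequality gives $\eta>0.0217>1/50$.

*The case $p\le5$.* Fix $n\geq 1$, and put $R=1+S+\dots+S^{n-1}$ and $\mathbf e=\mathbf a-S\mathbf b$. Since $S^*\mathbf e=0$, the vectors $S^i\mathbf e$ are pairwise orthogonal. So
$$n\bigl(\|\mathbf a\|^2-\|\mathbf b\|^2\bigr)=\|R\mathbf e\|^2\le2\|R\mathbf a\|^2+2\|R\mathbf b\|^2.$$
Expanding the right side gives
$$0\le\|\mathbf a\|^2+3\|\mathbf b\|^2+4\sum_{j=1}^{n-1}\Bigl(1-\frac jn\Bigr)\bigl((\mathbf a,S^j\mathbf a)+(\mathbf b,S^j\mathbf b)\bigr).$$
By (9) and (10), this implies
$$4\theta\eta\ge2\Bigl(1+\frac1p\Bigr)s-1-\frac3p,$$
where
$$s=\sum_{j=1}^{n-1}\Bigl(1-\frac jn\Bigr)\frac{p-1}{p^j}=1-\frac1n\sum_{i=0}^{n-1}p^{-i}>1-\frac p{n(p-1)},$$
$$\theta=\sum_{|j|<n}\Bigl(1-\frac{|j|}n\Bigr)p^j=\frac1n\Bigl(\sum_{i=0}^{n-1}p^i\Bigr)\Bigl(\sum_{i=0}^{n-1}p^{-i}\Bigr)<\frac{p^{n+1}}{n(p-1)^2}.$$
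Therefore
$$\eta\ge\frac{(p-1)^2}{4p^{n+1}}\left(\frac{n(p-1)}p-\frac{2(p+1)}{p-1}\right).$$
For $(p,n)=(2,14),(3,7),(5,4)$, the right side equals $2^{-17}$, $2\cdot3^{-9}$ and $4\cdot5^{-6}$ respectively. Each is at least $2^{-17}$. ∎

## 5. An inequality on the circle

Fix a cusp $v$. For a finite measure $\mu$ on $\mathbb R/\mathbb Z$, put $U_\mu=g_v*\mu$ and $\mathcal D(\mu)=\int U_\mu\,d\mu$.

**Lemma 10.** *Let $\mu$ and $\nu$ be positive measures of the same mass $N>0$. Suppose that $U_\mu-U_\nu$ differs by a constant from a continuous function $\psi\ge0$. Then*
$$\mathcal D(\mu)\le\frac{36}{25}\,\mathcal D(\nu)+12N\int_0^1\psi(r)\,dr.$$

*Proof.* Dividing $g_v$ and $\psi$ by $\ell_v$, we may assume that $\ell_v=1$. Convolve $\mu$, $\nu$ and $\psi$ with the heat kernel. This preserves the hypotheses and $\int\psi$. By their Fourier series, the discrepancies converge to the original ones as the time tends to $0$. So we may assume that everything is smooth.

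Put $u=U_\mu'$. Then $u'=N-\mu\le N$ and $\int u=0$. Integration by parts gives
$$\mathcal D(\mu)=\int u^2,\qquad\mathcal D(\nu)=\int(u-\psi')^2.$$
Define
$$w=u^2-12N\psi,\qquad\phi=\operatorname{sgn}(u)\sqrt{\max(w,0)}.$$
Since $\psi\ge0$, we have $\phi u\ge\phi^2\ge 0$.

The open set $\{w>0\}$ omits the zeros of $u$, so it is not the whole circle. On each of its component intervals, $u$ has constant sign and $w$ vanishes at both ends. There $\phi w'=\pm\frac23(w^{3/2})'$, which integrates to zero. Consequently
$$0=\int\phi w'=2\int\phi uu'-12N\int\phi\psi'\le2N\int\phi u-12N\int\phi\psi'.$$
Thus $\int\phi\psi'\le\frac16\int\phi u$, and so
$$\int\phi\,(u-\psi')\ge\frac56\int\phi u\ge\frac56\int\phi^2.$$
By Cauchy–Schwarz, $\int\phi^2\le\frac{36}{25}\mathcal D(\nu)$. Finally, integrate the inequality $u^2\le\phi^2+12N\psi$. ∎

## 6. Characteristic zero

Let $\operatorname{char}k=0$ and $p=13$. Extend the $p$-adic absolute value of $\mathbb Q$ to $k$. Let $\mathcal O$ be its valuation ring and $\kappa$ its residue field, which is algebraically closed.

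Extend this absolute value to $K$ by the Gauss norm, and then to $\bar K$. The residue field of $K$ is $\tilde K=\kappa(t)$, and that of $\bar K$ is an algebraic closure of $\tilde K$. The curve $E$ has good reduction, namely the Legendre curve $\tilde E/\tilde K$.

A tilde denotes reduction of forms or cycles. We identify the cusps $0,1,\infty$ of $K$ with those of $\tilde K$.

**Lemma 11.** *Let $Z=Z_F$ for a form $F$ over $K$. At each cusp $v$ there is a continuous function $\psi_v\ge0$ such that*
$$U_{v,\tilde Z}-U_{v,Z}=\psi_v-\int\psi_v,\qquad\sum_v\int\psi_v\le H(Z)-H(\tilde Z).$$

*Proof.* Scale $F$ so that $F\in\mathcal O[t][x]$, its coefficients are coprime in $k[t]$, and $\tilde F\ne0$. Then $\tilde Z=Z_{\tilde F}$. At the cusps $0,1,\infty$ use the respective coordinates
$$(\pi,\xi)=(t,\ x),\qquad(t-1,\ x-1),\qquad(1/t,\ x/t).$$

In each case the points of order two have $\xi=0$, $\xi=\pi$, and $\xi=1$ or $-1$. On the Tate curve, the two points $u=\pm q^{1/2}$ have $v(x_v)\ge1$, while $u=-1$ has $v(x_v)=0$. Comparing the differences of these coordinates shows that $x_v=\alpha\xi+\beta$ with $v(\alpha)=0$ and $v(\beta)\ge1$.

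Since $0\le\ell_v\|r\|\le1$, we may therefore use $\xi$ in place of $x_v$ in the definition of $\Phi_{v,F}$. The same is true over $\tilde K$.

Write $F=\sum a_{ij}\xi^i\pi^j$, a finite sum with $a_{ij}\in\mathcal O$ and $j\in\mathbb Z$. Then
$$\Phi_{v,F}(r)=\min\{\,j+2i\|r\|:a_{ij}\ne0\,\}+|Z|\,g_v(r).$$
Reduction can only delete monomials. Hence $\psi_v=\Phi_{v,\tilde F}-\Phi_{v,F}$ is nonnegative. Lemma 4(b) gives the first formula, with $\int\psi_v=c_v(\tilde F)-c_v(F)$.

At the good places of $K$ we have $c_v(F)=0$. At the good places of $\tilde K$ we have $c_v(\tilde F)\ge0$. The sum formula in Lemma 4(b) now gives the inequality. ∎

**Lemma 12.** *Let $G$ be a form over $\tilde K$ such that $Z_G$ is supported on torsion points. Then $Z_G=\tilde W$ for some cycle $W$ on $E$ supported on torsion points, possibly with negative coefficients. Moreover, $\nu_{v,W}=\nu_{v,Z_G}$ at each cusp.*

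*Proof.* *Torsion of order prime to $p$.* We use Igusa's theorem [Ig]: over an algebraically closed constant field of characteristic not dividing $n$, the $x$-coordinates of the $n$-torsion of the generic elliptic curve generate an extension of the $j$-line with group $\mathrm{SL}_2(\mathbb Z/n)/\{\pm1\}$.

The Legendre line is the cover of level $2$. So for even $n$ prime to $p$, the Galois image on $E[n]$ together with $-1$ generates the group of all automorphisms of determinant $1$ that are trivial on $E[2]$. The same holds for $\tilde E[n]$. The reduction isomorphism $E[n]\to\tilde E[n]$ therefore matches the orbits under Galois and $\pm1$.

*Torsion of $p$-power order.* Let $v$ be a supersingular place of $\tilde K$. In the formal group at $v$,
$$[p](z)=\sum_{i\ge1}c_iz^{pi},\qquad v(c_1)=1,\qquad v(c_i)\ge1\ \ (i<p),\qquad v(c_p)=0.$$
Here $v(c_1)=1$ because the Hasse invariant has simple zeros.

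Every point of $p$-power order lies in this formal group. By the Newton polygon, a point of order $p$ has $v(z)=1/(p(p-1))$, and each further division by $p$ divides $v(z)$ by $p^2$. A point of exact order $p^a$, with $a\ge1$, thus has degree at least $p^{2a-1}(p-1)$ over $\tilde K_v$.

There are $p^{a-1}(p-1)$ such points, and each has multiplicity $p^a$ in the rational divisor $[p^a]^*(O)$. Comparing degrees shows that $p^a\sum_{\operatorname{ord}T=p^a}(T)$ is a prime divisor over $\tilde K_v$.

Every torsion point $Q$ of order prime to $p$ is rational over $\tilde K_v$, by Hensel's lemma. So for every $a\ge0$,
$$C(Q,a)=p^a\sum_{\operatorname{ord}T=p^a}(Q+T)$$
is a prime divisor over $\tilde K_v$. Since $Z_G$ is a rational divisor,
$$Z_G=\sum_{Q,a}n(Q,a)\,C(Q,a)$$
with integers $n(Q,a)$. These depend only on $a$ and on the orbit of $Q$ under Galois and $\pm1$.

*Lifting.* Let $Q'$ be the lift of $Q$ of order prime to $p$. The kernel of $[p^a]$ is finite and flat, so reduction $E[p^a]\to\tilde E[p^a]$ is surjective on geometric points, with fibres of size $p^a$. Hence $C(Q,a)$ is the reduction of
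$$C'(Q,a)=\sum_{T\in E[p^a]}(Q'+T)-p\sum_{T\in E[p^{a-1}]}(Q'+T),$$
where the second sum is omitted for $a=0$. Put $W=\sum n(Q,a)\,C'(Q,a)$. By the first step, $W$ is invariant under $\Gamma$ and $[-1]$. By construction, $\tilde W=Z_G$.

Finally, $2W$ is an integer combination of cycles $Z_F$ with $H(Z_F)=0$. For each of these, Lemma 11 forces $\psi_v=0$. Thus $U_{v,W}=U_{v,\tilde W}$. Since $|W|=|\tilde W|$, the measures agree. ∎

*Proof of Theorem 3 in characteristic $0$.* Suppose that $P$ is non-torsion and $\eta=\eta(P)<1/50$. Put $Z=Z(P)=Z_F$, so that $H(Z)=\chi\eta$.

By Lemma 11, $H(\tilde Z)\le H(Z)<\chi/50$. By Proposition 9 in characteristic $13$, an irreducible factor of $\tilde F$ vanishing at a non-torsion point would contribute at least $\chi/50$ to $H(\tilde Z)$. So $\tilde Z$ is supported on torsion points.

Let $W$ be the torsion cycle with $\tilde W=\tilde Z$ given by Lemma 12. Define the cycle
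$$W_1=\sum_{Q:\ W(Q)=1}(Q),$$
and put $N'=|Z+W_1|=|W+W_1|>0$.

Every coefficient $n$ of $W+W_1$ is an integer different from $1$, so $n^2\ge2n$. By (7),
$$\mathcal D(W+W_1)\ge2\chi N'.$$

The points of $Z$ are distinct and non-torsion, so all coefficients of $Z+W_1$ are $0$ or $1$. By (6),
$$\mathcal D(Z+W_1)\le\chi N'(1+2\eta).$$

At each cusp, apply Lemma 10 to the positive measures
$$\mu=\nu_{v,W+W_1}=\nu_{v,\tilde Z}+\nu_{v,W_1},\qquad\nu=\nu_{v,Z+W_1},$$
with the function $\psi_v$ of Lemma 11. Summing over the cusps gives
$$\mathcal D(W+W_1)\le\frac{36}{25}\,\mathcal D(Z+W_1)+12N'\chi\eta.$$

Combine the last three inequalities and divide by $\chi N'$:
$$2\le\frac{36}{25}(1+2\eta)+12\eta.$$
This says that $\eta\ge7/186>1/50$, a contradiction. Theorem 3 is proved, and with it Theorem 1. ∎
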